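\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\U}{\mathrm{U}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SH}{SH}
\newcommand{\bfz}{\mathbb{Z}}
\newcommand{\bfc}{\mathbb{C}}
\newcommand{\bfr}{\mathbb{R}}
\newcommand{\fo}{\mathfrak{o}}
\DeclareMathOperator{\coker}{coker}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}

\begin{document}

\title[Contact spheres with infinitely many Stein fillings]
{$E_8$-plumbings and contact spheres with infinitely many Stein fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
A {\it Stein domain} is a compact complex manifold $W$ presented as a regular
sublevel set of a strictly plurisubharmonic function~$\rho$. The complex
tangencies of $\partial W$ form a contact structure, and $W$ is a {\it Stein
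filling} of any contact manifold contactomorphic to this boundary. The form
$-dd^c\rho$ is symplectic, and by adding a cylindrical end one obtains the
{\it completion}~$\widehat{W}$, whose symplectomorphism type is a deformation
invariant of~$W$. We call two Stein domains {\it formally equivalent} if some
diffeomorphism between them identifies the homotopy classes of their almost
complex structures.

By the theorem of Eliashberg, Floer, Gromov and McDuff \cite{elia91,mcdu91},
every Stein filling of the standard contact sphere $S^{2n-1}$ is diffeomorphic
to a disc. Ding and Geiges~\cite{dige04}, completing work of Eliashberg and of
Geiges, used this to find exotic contact structures on all these spheres that
are {\it homotopically trivial}, which means that the almost complex structure
they define along $S^{2n-1}$ extends over~$D^{2n}$.

How many Stein fillings can such a contact sphere have? We show that no
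finiteness holds, even after the underlying almost complex manifold has been
fixed.

\begin{thm}
\label{thm:one}
For every $n\geq 3$ there is a homotopically trivial contact structure on the
standard sphere $S^{2n-1}$ with infinitely many Stein fillings that are all
formally equivalent, but whose completions are pairwise non-symplectomorphic.
\end{thm}

Contact $3$-manifolds with infinitely many Stein fillings go back to
Smith~\cite{smit01} and Ozbagci--Stipsicz~\cite{ozst04}. For recent planar
examples see Baykur~\cite{bayk26}, and for Stein structures on a fixed
$4$-manifold that are not determined by their boundary see Iida~\cite{iida26}.

In higher dimensions, infinite families were found by Oba~\cite{oba18} in
dimensions $\equiv 3$ mod~$4$, and by Zhou~\cite{zhou23} in all odd
dimensions. These fillings are told apart by their homology. That approach is
of little use for spheres: a Stein filling of $S^{2n-1}$ is
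$(n-1)$-connected, and its homology is determined by its Euler characteristic.
Lazarev~\cite{laza20} constructed contact structures, on spheres in
particular, with any prescribed finite number of distinct Stein fillings. His
construction requires new surgeries for each additional filling. To our
knowledge, in dimensions $\geq 5$ there was no example of a contact sphere
with infinitely many Stein fillings, nor of any contact manifold with
infinitely many formally equivalent ones.

In half of the dimensions the formal type can be made to vary as well.

\begin{thm}
\label{thm:two}
For every even $n\geq 4$ there is a homotopically trivial contact structure on
$S^{2n-1}$ with infinitely many Stein fillings that have the same intersection
form, but are pairwise formally inequivalent. For $n\equiv 0$ {\rm mod}~$4$
they are pairwise non-homeomorphic.
\end{thm}

The phenomenon of Theorem~\ref{thm:one} occurs on every Stein domain with
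enough middle-dimensional topology.

\begin{thm}
\label{thm:three}
For every $n\geq 3$ there is a number $r$ with the following property. If a
connected Stein domain $W$ of real dimension $2n$ contains $r$ disjoint
smoothly embedded copies of $S^n\times S^n-D^{2n}$, then $W$ carries infinitely
many Stein structures that are homotopic to the given one as almost complex
structures, have contactomorphic boundaries, and have pairwise
non-symplectomorphic completions.
\end{thm}

The idea we take from~\cite{dige04} is that the homotopy class of a contact
sphere is a single top-dimensional obstruction, which can be moved in both
directions by summing with $S^n\times S^n$ and with $E_8$-plumbings. We apply
it to a cobordism in place of a filling, so that one correction serves
infinitely many fillings at once. The cobordism starts from a contact manifold
filled by a sequence of fibre bundles $X_k$ over a punctured torus. These are
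of the kind used by Zhou~\cite{zhou23}; their boundary is a spinal open book in
the sense of~\cite{lvw18}. Passing to a sphere by flexible surgery, as is also
done in~\cite{bgmz22}, destroys the torsion in $H^n(X_k)$ that distinguishes
the bundles. Our main point is that this torsion can be recovered, either from
symplectic cohomology or from a Chern class. The invariant used in the first
case is a close relative of Lazarev's surjection from $H^n$ onto the
Grothendieck group of the wrapped Fukaya category~\cite{laza19}.

We do not know whether the fillings in Theorem~\ref{thm:one} can be taken to
be discs. The limits of the method are discussed at the end of the note.

\section{Bundles over the punctured torus}
Throughout we assume $n\geq 3$, and (co)homology has integer coefficients. We
work with Weinstein domains and cobordisms. Every Weinstein domain is
homotopic to a Stein domain, and a homotopy changes neither the contact
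boundary nor the completion \cite[Chapters 11 and~13]{ciel12}.

Let $(\Sigma,\lambda)$ be the Milnor fibre of
$z_1^{2n}+\cdots+z_n^{2n}$. This is a Weinstein domain of dimension $2n-2$,
homotopy equivalent to a wedge of $(n-1)$-spheres. The differential of the
polynomial defines a trivialisation $\theta_\Sigma$ of the complex bundle
$T\Sigma\oplus\bfc$. We arrange that $\alpha=\lambda|_{\partial\Sigma}$ is a
constant multiple of the standard contact form on the Brieskorn manifold, whose
Reeb flow is the Hopf flow. During one period this flow rotates $\bfc^n$ once
and the normal line of the hypersurface $2n$ times. Hence an $l$-fold covered
Reeb orbit has mean index
\begin{equation}
\label{eqn:mean}
l\cdot(2n-4n)=-2nl
\end{equation}
with respect to~$\theta_\Sigma$, cf.~\cite{kwko16}.

We choose a product $\varphi$ of Dehn twists along vanishing cycles, and of
their inverses, that acts with infinite order on $H_{n-1}(\Sigma)$. For $n$
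even we take a single twist along a vanishing cycle~$L$. The Dynkin diagram is
connected, so there is a class $a$ with $a\cdot L=1$, and the Picard--Lefschetz
formula gives
\begin{equation}
\label{eqn:PL}
\varphi^k_*a-a=\pm k[L].
\end{equation}
For $n$ odd the monodromy group is infinite, since the singularity is not
simple \cite[Section~3]{agv88}, and an infinite subgroup of
$\mathrm{GL}_N(\bfz)$ contains an element of infinite order.

In either case $\varphi$ is the monodromy of a loop of regular fibres in a
morsification. All these fibres carry trivialisations like~$\theta_\Sigma$,
and near their boundaries the trivialised family extends over the whole base
disc. It follows that $\varphi^*\theta_\Sigma$ is homotopic to $\theta_\Sigma$
relative to a neighbourhood of~$\partial\Sigma$. As $\Sigma$ is simply
connected with connected boundary, we have $\varphi^*\lambda=\lambda+dh$ with
$h=0$ near~$\partial\Sigma$.

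Let $S$ be the punctured torus, regarded as the Weinstein domain obtained from
an annulus $A$ by attaching a $1$-handle that joins its two boundary circles.
Let $\beta$ be one of these circles. Write $X_0$ for the product
$\Sigma\times S$ with rounded corners, and $Y$ for its contact boundary. Let
$X_A\subset X_0$ be the rounded product of $A$ with a slightly smaller copy
of~$\Sigma$. Adding a small multiple of a Lyapunov function on $\Sigma$ to one
on~$S$, one sees that $C=X_0-\mathrm{Int}\,X_A$ is a Weinstein cobordism.

Near $\mathrm{supp}(\varphi)\times\beta$ the contact form on $\partial X_A$ is
$\lambda+dt$, where $t$ is a coordinate on~$\beta$. The formula
\[ f(x,t)=\bigl(\varphi(x),\,t-h(x)\bigr) \]
therefore defines a diffeomorphism of $\partial X_A$, equal to the identity
elsewhere, that preserves the contact form. For $k\geq 1$ set
\[ X_k=X_A\cup_{f^k}C. \]
This is a Weinstein domain with boundary~$Y$, and $\chi(X_k)=\chi(X_0)$.

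The shift in $t$ can be undone linearly, through maps that preserve the
restriction of the symplectic form to~$\partial X_A$. So, as an almost complex
manifold relative to its boundary, $X_k$ is the $\Sigma$-bundle over $S$
obtained by cutting $\Sigma\times S$ along $\Sigma\times\beta$ and regluing
with~$\varphi^k$. Let $\theta$ be the stable trivialisation of the complex
bundle $TX_0|_Y$ given by $\theta_\Sigma$ and a trivialisation of~$TS$.

\begin{lem}
\label{lem:top}
\begin{itemize}
\item[(a)] The trivialisation $\theta$ extends over every~$X_k$.
\item[(b)] The order of the torsion subgroup of $H^n(X_k)$ is an unbounded
function of~$k$.
\item[(c)] For $a\in H_{n-1}(\Sigma)$, the class $a\times\partial S\in H_n(Y)$
is sent to $\pm(\varphi^k_*a-a)\times\beta\in H_n(X_k)$. The map
$x\mapsto x\times\beta$ from $H_{n-1}(\Sigma)$ to $H_n(X_k)$ is injective.
\end{itemize}
\end{lem}

\begin{proof}
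(a) Insert a homotopy between $\theta_\Sigma$ and
$(\varphi^k)^*\theta_\Sigma$, fixed near $\partial\Sigma$, over a collar
of~$\beta$.

(b) Up to homotopy, $X_k$ is a bundle over a wedge of two circles with
monodromies $\varphi^k$ and the identity, the second circle being~$\beta$.
Hence
\[ H^n(X_k)\cong\coker\bigl((\varphi^k)^*-1\bigr)\oplus H^{n-1}(\Sigma), \]
where the cokernel is taken on $H^{n-1}(\Sigma)$. Given $N$, choose $k$ with
$(\varphi^k)^*\equiv 1$ mod~$N$. Since $\varphi^*$ has infinite order,
$(\varphi^k)^*-1$ is $N$ times a non-zero matrix. Its cokernel then has a
finite cyclic summand of order divisible by~$N$.

(c) Cutting $S$ along $\beta$ gives a pair of pants, over which the bundle is
trivial. The product of a cycle representing $a$ with this pair of pants is the
required homology. For the second claim, the same description of $X_k$
identifies $H_n(X_k)$ with $\ker(\varphi^k_*-1)\oplus H_{n-1}(\Sigma)$, and
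$x\times\beta$ with $(0,x)$.
\end{proof}

\section{A symplectic invariant}
For a Liouville domain $W$ let $c_W\colon H^*(W)\to\SH^*(W)$ be the natural map
to symplectic cohomology with integer coefficients. We use the following
results.
\begin{itemize}
\item[(i)] An exact symplectic embedding $j\colon W\to W'$ of Liouville domains
of equal dimension induces a transfer map $j^!\colon\SH^*(W')\to\SH^*(W)$ with
$j^!\circ c_{W'}=c_W\circ j^*$, see \cite{vite99,cioa18}.
\item[(ii)] For a boundary connected sum, the transfer map
$\SH^*(W\natural V)\to\SH^*(W)\oplus\SH^*(V)$ is an isomorphism
\cite{ciel02,cioa18}.
\item[(iii)] A flexible Weinstein domain has $\SH^*=0$, see~\cite{musi18}.
\item[(iv)] Let $E$ be a $2n$-dimensional cobordism built on a contact manifold
from handles of index $\leq n$, with an almost complex structure extending the
one given along the negative boundary. Then $E$ has a flexible Weinstein
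structure in this homotopy class. Any two such structures are Weinstein
homotopic, with the negative boundary fixed up to scaling
\cite[Chapters 13 and~14]{ciel12}.
\end{itemize}

For $W$ of dimension $2n$ define
\[ K(W)=\ker\bigl(c_W\colon H^n(W)\to\SH^*(W)\bigr),\qquad
Q(W)=H^n(W)/K(W). \]
Thus $Q(W)$ is a finitely generated abelian group. By~(i) we have
$j^*K(W')\subset K(W)$ for exact embeddings, and by~(ii) we have
$Q(W\natural V)\cong Q(W)\oplus Q(V)$.

The group $Q(W)$ depends only on the symplectomorphism type of~$\widehat{W}$.
Indeed, a symplectomorphism $\Phi\colon\widehat{W}\to\widehat{W}'$ may be
assumed exact \cite[Lemma~11.2]{ciel12}. It maps $W$ into the image of $W'$
under the Liouville flow for some large time, so $\Phi^*K(W')\subset K(W)$, and
the same applies to~$\Phi^{-1}$. In particular, $K(W)$ is unchanged under
Weinstein homotopies.

\begin{lem}
\label{lem:index}
For every $k$ we have $K(X_k)=0$.
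\end{lem}

\begin{proof}
Write the Liouville forms as $\rho\alpha$ near $\partial\Sigma=\{\rho=1\}$ and
as $s\,dt$ near $\partial S=\{s=1\}$. Round the corner along a strictly convex
arc in the $(\rho,s)$-plane. Over this arc the Reeb field of $Y$ is
$uR_\alpha+v\partial_t$, with coefficients $u,v\geq 0$ that are constant along
orbits, and $v=0$ only where $\rho=1$. On the face $\{s=1\}$ the Reeb field
is~$\partial_t$. So a closed orbit outside $\{\rho=1\}$ projects to a non-zero
multiple of $\partial S$, and is not contractible in~$X_k$.

On the face $\{\rho=1\}$ the Reeb flow and its linearisation are the product of
those of $\alpha$ with the identity of~$S$. An orbit there bounds a disc in a
fibre, so its mean index is given by~(\ref{eqn:mean}). There is no dependence
on the disc, since $TX_k$ is stably trivial.

Compute $\SH^*(X_k)$ with Hamiltonians that are $C^2$-small Morse functions in
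the interior and radial on the end, with slope not a Reeb period. Make each of
them non-degenerate by a small perturbation near its non-constant orbits. The
mean index is continuous, and it differs from the Conley--Zehnder index $\mu$
by at most~$n$, see~\cite{saze92}. Hence all contractible generators other than
the critical points have $|\mu|\geq 2$. In the grading for which $c_{X_k}$ has
degree zero, such a generator has degree $n-\mu$, so none has degree $n-1$.

The critical points span a subcomplex that computes $H^*(X_k)$, and the
quotient of the contractible part of the Floer complex by it vanishes in degree
$n-1$. Thus $H^n(X_k)$ injects into each of these Floer groups, and therefore
into their direct limit.
\end{proof}

Over the rationals, the next lemma would follow from the surgery formula
of~\cite{bee12}. We give a direct proof over the integers.

\begin{lem}
\label{lem:flex}
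Let $W=X\cup E$ be obtained from a Weinstein domain $X$ by attaching a flexible
Weinstein cobordism. Then $K(W)$ contains the image of $H^n(W,X)$.
\end{lem}

\begin{proof}
Order the handles of $E$ by their index, and let $h_1,\ldots,h_q$ be those of
index~$n$. The classes $x_1,\ldots,x_q$ dual to their cores generate
$H^n(W,X)$. Fix one of them, say~$x_i$.

Embed $V=S^n\times D^n$ in $\bfc^n$ as a tubular neighbourhood of the round
sphere in $\bfr^{n+1}$, and give it a flexible Weinstein structure in the
induced almost complex class. Then $W'=W\natural V$ is obtained from $X$ by
attaching a flexible cobordism. Smoothly, $W'$ is $W$ with one more $n$-handle
$h_0$ attached along a trivially framed unknot. The dual class
$x_0\in H^n(W')$ restricts to zero on~$W$. By (ii) and~(iii) we have
$x_0\in K(W')$.

Slide $h_i$ over~$h_0$. This does not change the framed isotopy class of the
attaching link of $h_1,\ldots,h_q$. We obtain a smooth embedding
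$j\colon W\to W'$, equal to the identity on~$X$, such that $j^*x_0=x_i$ and
such that $W'$ is built from $j(W)$ by attaching one $n$-handle.

The embedding $j$ respects the almost complex structures up to homotopy
relative to~$X$. To see this, let $\iota\colon W'\to W$ be the embedding that
shrinks $W$ slightly and places $V$, in its standard position, in a ball in
the boundary collar. It respects the almost complex structures by our choice
for~$V$. The sphere over which $h_i$ was slid bounds an $(n+1)$-disc in that
ball. So, for the handle parametrisation provided by this disc, $\iota\circ j$
is isotopic to the identity relative to~$X$.

Push the Weinstein structure of $W$ forward to $j(W)$, and extend it flexibly
over the remaining handle by~(iv). By the uniqueness part of~(iv), the result
is homotopic to the original structure on~$W'$. Hence $x_0$ still lies in
$K(W')$, while $j$ is now an exact embedding. It follows that
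$x_i=j^*x_0\in K(W)$.
\end{proof}

\begin{prop}
\label{prop:Q}
If $E$ is a flexible Weinstein cobordism with negative boundary~$Y$, then
$Q(X_k\cup E)\cong H^n(X_k)$.
\end{prop}

\begin{proof}
Put $W=X_k\cup E$. As $E$ has no handles of index greater than~$n$, the
sequence
\[ H^n(W,X_k)\longrightarrow H^n(W)\longrightarrow H^n(X_k)
\longrightarrow 0 \]
is exact. The kernel of the second map is contained in $K(W)$ by
Lemma~\ref{lem:flex}, and it contains $K(W)$ by (i) and Lemma~\ref{lem:index}.
\end{proof}

\section{Cobordisms to the sphere}
Let $M$ be an oriented $2n$-manifold with an almost complex structure on the
complement of a disc, and write $\fo(M)\in\pi_{2n-1}(\SO_{2n}/\U_n)$ for the
obstruction to extending it. Put $g=\fo(S^{2n})$. We need the following facts,
for which see \cite{kahn69} and~\cite{dige04}.
\begin{itemize}
\item[(v)] The element $g$ generates the kernel of the stabilisation map to
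$\pi_{2n-1}(\SO/\U)$. It has finite order for $n$ odd.
\item[(vi)] $\fo(M\#M')=\fo(M)+\fo(M')-g$.
\item[(vii)] If $n=2m$, the manifold $M$ is closed, and the complex tangent
bundle is trivial on the complement of the disc, then
\[ \fo(M)=\Bigl(\frac12\chi(M)+\frac{(-1)^{m+1}}{4}\,p_m[M]\Bigr)\cdot g. \]
\item[(viii)] For $n=2m\geq 4$, let $M_{E_8}$ be the boundary connected sum of
$|bP_{4m}|$ copies of the $E_8$-plumbing, closed off by a disc. This manifold
is $(n-1)$-connected, and it is parallelisable away from the disc. Its middle
Betti number and its signature both equal $b=8|bP_{4m}|$. Moreover,
$p_m[M_{E_8}]=b/d_m$, where the coefficient $d_m$ of $p_m$ in the
$L$-polynomial satisfies $0<d_m\leq 32/81$.
\end{itemize}
Statement (vii) includes the vanishing of the stable part of the obstruction,
which is proved in the last section of~\cite{dige04}.

\begin{prop}
\label{prop:cob}
Let $\theta'$ be a stable trivialisation of the complex contact bundle of~$Y$,
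and suppose that $(Y,\theta')$ is framed null-bordant. Then there is a flexible
Weinstein cobordism $E$ from $Y$ to a homotopically trivial contact structure
on $S^{2n-1}$, such that $\theta'$ extends to a stable trivialisation of the
complex bundle~$TE$.
\end{prop}

\begin{proof}
Remove a disc from a framed null-bordism. This gives a framed cobordism $E'$
from $Y$ to $S^{2n-1}$, which we make $(n-1)$-connected by framed surgery in
the interior. Then the pair $(E',S^{2n-1})$ is $(n-1)$-connected. Since
$n-1\leq 2n-4$, Wall's theorem~\cite{wall71} shows that $E'$ is built on $Y$
from handles of index $\leq n$.

The framing defines a stable complex structure on~$E'$. The map
$\SO_{2n}/\U_n\to\SO/\U$ is $(2n-1)$-connected, so this comes from an almost
complex structure extending the one along~$Y$. The framing extends over the
removed disc. Hence, by~(v), the obstruction $\fo(E'\cup D^{2n})$ is a multiple
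of~$g$.

We now take interior connected sums with closed $(n-1)$-connected manifolds
whose complex tangent bundle is trivial away from a disc. This preserves the
boundary, the bound on the indices of the handles, and the extension
of~$\theta'$.

For $n$ odd, $S^n\times S^n$ is parallelisable, so by (vi) summing with it
changes the obstruction by~$-g$. Since $g$ has finite order, we can reach zero.

For $n$ even, (vi) and (vii) show that summing with $S^n\times S^n$ changes the
obstruction by~$+g$. By (viii), summing with $M_{E_8}$, suitably oriented,
changes it by
\[ \frac{b}{2}\Bigl(1-\frac{1}{2d_m}\Bigr)\cdot g, \]
and this is a negative multiple of $g$ because $d_m<1/2$. Again we can reach
zero.

Apply (iv) to the resulting cobordism~$E$. The vanishing of the obstruction
says that the contact structure induced on $S^{2n-1}$ is homotopically trivial.
\end{proof}

For any such $E$, the manifolds $W_k=X_k\cup E$ are Stein fillings of one and
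the same contact sphere. They are $(n-1)$-connected, because $\partial W_k$ and
the pair $(W_k,\partial W_k)$ are. They are all glued from the same three
pieces $X_A$, $C$ and~$E$, so their Euler characteristic and, by Novikov
additivity, their signature do not depend on~$k$. In particular, neither does
$b_n(W_k)$.

\section{Proof of Theorems \ref{thm:one}, \ref{thm:two} and \ref{thm:three}}
We begin with a consequence of Wall's classification.

\begin{lem}
\label{lem:finite}
Consider compact $(n-1)$-connected almost complex $2n$-manifolds with boundary
$S^{2n-1}$ and a given middle Betti number. If $n$ is odd, they fall into
finitely many formal equivalence classes. For $n$ even the same holds for those
with $c_{n/2}=0$. If $n\equiv 2$ {\rm mod}~$4$, there are finitely many
diffeomorphism types without any assumption on~$c_{n/2}$.
\end{lem}

\begin{proof}
By~\cite{wall62}, the diffeomorphism type is determined by the intersection
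form together with the normal bundles, in $\pi_{n-1}(\SO_n)$, of spheres
representing a basis of~$H_n$. There are finitely many unimodular forms of a
given rank. The group $\pi_{n-1}(\SO_n)$ is finite for $n$ odd. For $n$ even,
its elements are determined up to finite ambiguity by the Euler class and, if
$4$ divides~$n$, the Pontrjagin class $p_{n/4}=\pm 2c_{n/2}$. This bounds the
number of diffeomorphism types.

On a fixed manifold, homotopy classes of almost complex structures are
classified by $H^n$ with coefficients in $\pi_n(\SO/\U)$. This coefficient
group is finite unless $n\equiv 2$ mod~$4$, in which case it is infinite cyclic
and detected by~$c_{n/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:one}]
The framed manifold $(Y,\theta)$ bounds~$X_0$. Let $E$ be the cobordism given
by Proposition~\ref{prop:cob} for $\theta'=\theta$, and let $W_k=X_k\cup E$. By
Proposition~\ref{prop:Q} and Lemma~\ref{lem:top}~(b), there is a sequence of
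indices $k$ along which the order of the torsion subgroup of $Q(W_k)$ is
strictly increasing. The corresponding completions are pairwise
non-symplectomorphic. By Lemma~\ref{lem:top}~(a), the complex bundle $TW_k$ is
stably trivial. So Lemma~\ref{lem:finite} provides a subsequence of formally
equivalent fillings.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Let $a$ be as in~(\ref{eqn:PL}), and let $y\in H^{n-1}(Y)$ be Poincar\'e dual
to $a\times\partial S$. Write $x\in H^{n-1}(\U)$ for the primitive generator,
which transgresses to~$c_{n/2}$. Since $n-1$ is odd and the Chern character is
a rational isomorphism, there is a map $\gamma\colon Y\to\U$ with
$\gamma^*x=Ny$ for some $N>0$.

The framed bordism class of $(Y,\gamma\cdot\theta)$ depends only on the image
of $\gamma$ in $[Y,SG]$, where $SG$ is the space of stable degree one self-maps
of spheres. This group is finite, because the homotopy groups of $SG$ are.
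Replacing $\gamma$ by a power, we may therefore assume that
$\theta'=\gamma\cdot\theta$ is null-bordant. Let $E$ be the corresponding
cobordism, and put $W_k=X_k\cup E$.

Stably, $TW_k$ is obtained from trivial bundles on $X_k$ and $E$ by clutching
along $Y$ with~$\gamma$. So $c_{n/2}(W_k)$ is, up to sign, the image of $Ny$
under the Mayer--Vietoris coboundary. Its Poincar\'e dual in $H_n(W_k)$ is then
the image of $\pm N(a\times\partial S)$. By Lemma~\ref{lem:top}~(c)
and~(\ref{eqn:PL}), this equals
\[ \pm kN\,[L\times\beta]. \]
The class $[L\times\beta]$ is non-zero in $H_n(X_k)$, and this group injects
into $H_n(W_k)$ since $H_{n+1}(W_k,X_k)=0$. Hence $c_{n/2}(W_k)$ is a non-zero
element of the free abelian group $H^n(W_k)$ that is divisible by~$k$.

Pass to a subsequence along which the divisibility of $c_{n/2}(W_k)$ is
strictly increasing and the intersection form is constant. These fillings are
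pairwise formally inequivalent. If $4$ divides~$n$, the divisibility of
$p_{n/4}=\pm 2c_{n/2}$ is strictly increasing too. By Novikov's theorem on the
topological invariance of rational Pontrjagin classes, the fillings are then
pairwise non-homeomorphic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
Let $P$ be the almost complex manifold underlying the fillings $W_k$ of
Theorem~\ref{thm:one}, with a stable trivialisation of its complex tangent
bundle. Put $r=b_n(P)+3$. We first embed $P$ in $W$ so that the almost complex
structures agree up to homotopy.

Join the $r$ copies of $S^n\times S^n-D^{2n}$ in $W$ to their boundary
connected sum~$T$, with standard basis $e_1,f_1,\ldots,e_r,f_r$ of $H_n(T)$.
The obstruction to stably trivialising the complex bundle $TW|_T$ is a
homomorphism from $H_n(T)$ to the cyclic group $\pi_{n-1}(\U)$. A change of
basis among the~$e_i$, with the dual change among the~$f_i$, is realised by a
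diffeomorphism of~$T$, see~\cite{wall62}. One such change makes the obstruction
vanish on $e_i$ for $i\geq 2$. A second one, involving only the indices
$i\geq 2$, makes it vanish on $f_i$ for $i\geq 3$. So the complex tangent
bundle is stably trivial on a boundary connected sum $T'\subset T$ of $r-2$
copies. Fix a trivialisation there.

The stable framings of $P$ and $T'$ define non-singular $(-1)^n$-quadratic
forms on their middle homology \cite[Chapter~5]{wall70}. The form of $T'$
contains a hyperbolic form of rank $2(r-3)=2b_n(P)$. If $q$ is the form of~$P$,
then $q\oplus(-q)$ is hyperbolic of that rank, so $q$ embeds isometrically in
the form of~$T'$. Realise this by a map $P\to T'$. By immersion theory, it is
homotopic to an immersion compatible with the stable framings. Since the
quadratic forms agree, the cores of the $n$-handles of $P$ are mapped to discs
with vanishing algebraic intersections and self-intersections. The Whitney
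trick removes all double points, and after shrinking $P$ we obtain a framed
embedding. It respects the stable complex structures, and hence the almost
complex structures, as $P$ has the homotopy type of an $n$-dimensional complex.

Joining $P$ to $\partial W$ by an arc, we can write $W=V\natural P$ as an
almost complex manifold. The inclusions of $V$ and $\partial V$ induce
isomorphisms on~$\pi_1$, and $V$ is a retract of~$W$, so it has no cohomology
above degree $n$ with any local coefficients. By duality, $(V,\partial V)$ is
$(n-1)$-connected. Thus $V$ has a Weinstein structure in the given almost
complex class, by \cite{wall71} and~(iv).

The domains $V\natural W_k$ are all formally equivalent to~$W$, and they all
have the same contact boundary. Finally,
$Q(V\natural W_k)\cong Q(V)\oplus Q(W_k)$, and the torsion subgroups of these
groups have pairwise distinct orders.
\end{proof}

\begin{rem}
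The last step applies to an arbitrary Stein domain $V$ of dimension $2n$. Since
the contact sphere of Theorem~\ref{thm:one} is homotopically trivial, it
follows that every Stein fillable contact structure in dimension $\geq 5$ is
homotopic, as an almost contact structure, to one with infinitely many formally
equivalent and pairwise non-symplectomorphic Stein fillings.
\end{rem}

\vspace{2mm}

Two features limit the method. First, regluing does not change the Euler
characteristic. By Lemma~\ref{lem:finite}, no family of Stein fillings of a
sphere with bounded Euler characteristic can satisfy the conclusion of
Theorem~\ref{thm:two} for $n$ odd, or contain infinitely many diffeomorphism
types for $n\equiv 2$ mod~$4$. So the restrictions on $n$ in that theorem
cannot be lifted by a construction of this kind. Secondly, $Q(W)$ is a quotient
of $H^n(W)$, and it vanishes for every Stein structure on the disc. A different
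invariant would be needed to remove the topological hypothesis from
Theorem~\ref{thm:three}.

\end{document}
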